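# Uniform Zilber–Pink Bounds for Traceless Abelian Varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a uniform form of the Zilber–Pink conjecture for abelian varieties in characteristic zero that have no factor defined over $\overline{\mathbb Q}$. The number and the degrees of the optimal subvarieties of a subvariety $V$ are bounded by a power of the degree of $V$, with an exponent depending only on the ambient dimension. We first show that, away from a divisor of controlled degree, $V$ is transverse to all algebraic subgroups at once. The bound then follows by induction on the dimension.

## 1. Introduction

The main application of the new gap principle is the following theorem of Gao–Ge–Kühne [GGK21].

**Theorem 1.1.** *There exists $c=c(g,d)$ with the following property. Let $(A,L)$ be a polarized abelian variety of dimension $g$ over an algebraically closed field of characteristic zero, $V\subseteq A$ a subvariety with $\deg_LV\le d$, and $\Gamma$ a subgroup of rank $r$. Then $V\cap\Gamma$ is covered by at most $c^{r+1}$ cosets contained in $V$.*

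Lin–Lu–Yap [LLY26] recently proved the underlying height gap over function fields of any characteristic. Mordell–Lang is a special case of the Zilber–Pink conjecture, so one expects the same uniformity there: the unlikely intersections of $V$ with algebraic subgroups should be controlled by $g$ and $d$ alone. We prove this in the function field case in characteristic zero.

Throughout, $K$ is an algebraically closed field of characteristic zero, and subvarieties are closed and irreducible. We call $A/K$ **traceless** if its $K/\overline{\mathbb Q}$-trace is zero. A **special** subvariety is a translate of an abelian subvariety by a torsion point. Let $\langle W\rangle$ be the smallest special subvariety containing $W$, and let
$$\delta(W)=\dim\langle W\rangle-\dim W$$
be the defect of $W$. Following Habegger–Pila [HP16], we call $W\subseteq V$ **optimal** for $V$ if $\delta(Y)>\delta(W)$ for all subvarieties $Y$ with $W\subsetneq Y\subseteq V$. The Zilber–Pink conjecture asserts that there are finitely many optimal subvarieties. Our main result is the following.

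**Theorem 1.2.** *There exists $c=c(g)$ such that the following holds. Let $A/K$ be a traceless abelian variety of dimension $g$, $L$ an ample line bundle, and $V\subseteq A$ a subvariety with $\deg_LV\le d$. Then*
$$\sum_{W\text{ optimal for }V}\deg_LW\le(2d)^{c}.$$

The bound is independent of $K$, of the moduli and endomorphism ring of $A$, and of the degree of the polarization. A power of $d$ is necessary. Let $A$ be simple of dimension $g\ge2$, and let $V$ be a smooth ample divisor through $0$. Then $[N]^{-1}V$ has degree $N^2\deg_LV$ and at least $N^{2g}$ optimal points, so $c(g)\ge g$.

Write $A^{[k]}$ for the union of the algebraic subgroups of codimension at least $k$. We also obtain a uniform bound in Pink's formulation of the conjecture, with translation by a group of finite rank allowed.

**Theorem 1.3.** *In the setting of Theorem 1.2, assume that $V-V$ generates $A$, and let $\Gamma\subseteq A(K)$ have rank $r$. Then $V\cap(\Gamma+A^{[\dim V+1]})$ lies in a divisor of $V$ of degree at most $(2d)^{c}$, where $c=c(g,r)$.*

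For example, let $C$ be a curve of genus $g$ with traceless Jacobian, under any Abel–Jacobi embedding, and let $n<g$. Then the $\mathbb Z$-linearly dependent $n$-tuples of points of $C$ lie in a divisor of $C^n$ of degree bounded in terms of $g$.

Both theorems follow from a transversality statement. We identify tangent spaces with subspaces of $\operatorname{Lie}A$ by translation.

**Theorem 1.4.** *There exists $c=c(g)$ such that the following holds. Let $(A,L)$ be as in Theorem 1.2, and let $Y\subseteq A$ be a subvariety of positive dimension with $\deg_LY\le d$. Write $\langle Y\rangle=\xi+B$. Then there is a divisor $Y^\flat\subset Y$ of degree at most $(2d)^c$, containing the singular locus, such that*
$$T_xY+\operatorname{Lie}B'\supseteq\operatorname{Lie}B\tag{1.1}$$
*for every $x\in Y\setminus Y^\flat$ and every special subvariety $\xi'+B'$ through $x$.*

For an individual traceless $A$, the finiteness of the set of optimal subvarieties is due to Barroero–Dill [BD22]. They also reduced the general conjecture to $\overline{\mathbb Q}$, where a proof appears in the recent preprint [OAI26]. These statements give no bound as $A$ varies. In families over number fields, Barroero–Capuano–Ge–Tropeano [BCGT26] treat flat subgroup schemes away from a degeneracy locus.

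Closest to our work are the results on transcendental unlikely intersections of Chatzidakis–Ghioca–Masser–Maurin [CGMM13], Pila–Scanlon [PS21] and Klingler–Tayou [KT25], and the effective geometric Zilber–Pink theorems of Binyamini–Daw [BD21] and Baldi–Urbanik [BU24]. We expect that an unspecified bound depending on $g$ and $d$ could be extracted from these. To our knowledge, the polynomial bound of Theorem 1.2 is new.

Our method requires a derivation that moves every factor of $A$. It does not prove the uniform conjecture over $\overline{\mathbb Q}$ or in positive characteristic, and it says nothing about points of small nonzero height.

### 1.1. Subgroups and differential equations

The algebraic subgroups of $A$ have unbounded degrees, so Bézout's theorem does not apply to them uniformly. Following Buium [Bui93] and Hrushovski–Pillay [HP00], we replace them by differential equations. A point killed by an endomorphism $\varphi$ lifts to a point $e$ of the universal vector extension with
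$$\varphi\,\ell(e)=0,$$
where $\ell$ is the logarithmic derivative. Letting $\varphi$ range over $\operatorname{End}(A)\otimes\mathbb C$ gives a single system of equations, of complexity depending only on $g$, which accounts for all subgroups.

We add to this system the failure of (1.1). By repeated differentiation, we place its solutions in boundedly many varieties on which the system is generically solvable. The Ax–Schanuel theorem, together with André's computation of the monodromy of abelian logarithms, then shows that none of these varieties dominates $Y$.

### 1.2. Outline of the paper

Section 2 reduces Theorem 1.4 to principally polarized abelian varieties over $\overline{\mathbb C(t)}$. Section 3 recalls the logarithmic derivative. Section 4 contains the degree estimate for differential equations and the application of Ax–Schanuel. We prove Theorem 1.4 in Section 5 and deduce Theorems 1.2 and 1.3 in Section 6.

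## 2. Degrees and Reductions

The degree of a closed set is the sum of the degrees of its irreducible components. In affine space, we use projective closures. We will use the following standard facts without further comment.

1. If $Z$ has degree $e$, then its intersection with any family of hypersurfaces of degree at most $D$ has degree at most $eD^{\dim Z}$. Linear projections do not increase degrees.
2. If $Z$ has degree $e$ and $y\notin Z$, then some hypersurface of degree at most $e$ contains $Z$ and misses $y$.
3. If $Z$ is irreducible of degree $e$, then the polynomials of degree at most $e$ vanishing on $Z$ generate its ideal at each smooth point.

The letter $C$ denotes a constant depending only on $g$, which may change from line to line. In the setting of Theorem 1.4, we call $x\in Y$ **exceptional** if it is singular, or if (1.1) fails for some special subvariety through $x$.

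We will prove the following special case in Section 5.

**Proposition 2.1.** *Let $K=\overline{\mathbb C(t)}$. Let $A/K$ be principally polarized of dimension $g$ with zero $K/\mathbb C$-trace, embedded in projective space by four times the polarization. Let $Y\subseteq A$ be a subvariety of positive dimension and degree at most $d$. Then some hypersurface of degree at most $(2d)^C$ contains all exceptional points of $Y$ but does not contain $Y$.*

### 2.1. The base field

**Lemma 2.2.** *Proposition 2.1 implies the same statement for a traceless principally polarized $A$ over any $K$.*

*Proof.* Let $K_0\subseteq K$ be an algebraically closed field of finite transcendence degree over which $A$, its embedding and $Y$ are defined. All special subvarieties are defined over $K_0$. The exceptional set is therefore a union of constructible sets defined over $K_0$, and the formation of its Zariski closure commutes with extension of algebraically closed fields. The existence of the hypersurface is then a question of linear algebra over $K_0$. So it suffices to embed $K_0$ in $\overline{\mathbb C(t)}$ in such a way that $A$ has zero trace over $\mathbb C$.

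Choose principally polarized representatives $A_1,\dots,A_s$ of the simple isogeny factors of $A$. The moduli point of each $A_i$ has an affine coordinate $j_i\in K_0\setminus\overline{\mathbb Q}$. Let $t_1,\dots,t_N$ be a transcendence basis of $K_0$. After a general linear change of this basis over $\mathbb Q$, we have $\partial j_i/\partial t_1\ne0$ for all $i$.

Embed $\overline{\mathbb Q}(t_2,\dots,t_N)$ in $\mathbb C$, send $t_1$ to $t$, and extend to $K_0$. Then no $j_i$ lies in $\mathbb C$. In characteristic zero, an abelian variety isogenous to a constant one is constant, and so are its polarizations. Hence the trace over $\mathbb C$ is zero. ∎

### 2.2. The polarization

**Lemma 2.3.** *Proposition 2.1 implies Theorem 1.4.*

*Proof.* Let $n=\dim Y$. Let $A_1$ be the abelian subvariety generated by $Y-Y$, and put $b=\dim A_1$. The alternating sum $f:Y^{2g}\to A_1$ is surjective. If $M=\sum p_i^*L$, then $2gM-f^*L$ is nef by the Cauchy–Schwarz inequality. A general fiber of $f$ has $M$-degree at least one, so
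$$\deg_LA_1\le(f^*L)^b\cdot M^{2gn-b}\le(2g)^bM^{2gn}\le(2d)^C.$$

Let $\lambda:A_1\to A_1^\vee$ be the polarization induced by $L$, and put $e=\deg\lambda\le(2d)^C$. Choose $\lambda'$ with $\lambda'\lambda=[e]$. Choose also an isogeny $v:A_1\to A_1'$ under which a principal polarization pulls back to the class of $L|_{A_1}$. The composite
$$u:A\xrightarrow{\ \phi_L\ }A^\vee\longrightarrow A_1^\vee\xrightarrow{\ \lambda'\ }A_1\xrightarrow{\ v\ }A_1'$$
restricts to $v\circ[e]$ on $A_1$. Let $q:A\to A_2'$ be the quotient by $A_1$, followed by any isogeny to a principally polarized abelian variety. Then $\psi=(u,q)$ is an isogeny onto $A'=A_1'\times A_2'$.

Let $L'$ represent four times the product polarization. Since $Y$ lies in a coset of $A_1$, we have
$$\psi^*L'|_Y\equiv4e^2L|_Y.$$
In particular $\deg_{L'}\psi(Y)\le(2d)^C$. Apply Lemma 2.2 to $\psi(Y)$, and let $Y^\flat$ be the preimage in $Y$ of the resulting hypersurface. It has $L$-degree at most $(2d)^C$.

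If $x\in Y\setminus Y^\flat$, then $\psi(Y)$ is smooth at $\psi(x)$. As $\psi$ is étale, $Y$ is smooth at $x$, and $d\psi$ identifies the two tangent spaces. Since $\psi$ preserves special subvarieties and special closures, (1.1) holds at $x$. ∎

## 3. The Logarithmic Derivative

Let $\mathcal M/\overline{\mathbb Q}$ be the moduli space of principally polarized abelian varieties of dimension $g$ with level $3$ structure. Let $\mathcal A\to\mathcal M$ be the universal family and $\pi:\mathcal E\to\mathcal A$ its universal vector extension. The bundle $\mathcal H=\operatorname{Lie}(\mathcal E/\mathcal M)$ is the first de Rham homology and carries the Gauss–Manin connection $\nabla$. Over $\mathbb C$, the kernel of $\exp:\mathcal H\to\mathcal E$ is the integral homology, which is horizontal. Hence
$$\theta=\nabla(\log)$$
is a well-defined $\mathcal H$-valued $1$-form on the total space $\mathcal E$. It is algebraic and defined over $\overline{\mathbb Q}$, being the vertical projection for the canonical connection on $\mathcal E$; see [MM74] and the appendices of [BP10]. On each fiber it is the Maurer–Cartan form.

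Let $K=\overline{\mathbb C(t)}$ and $\partial=d/dt$. Let $A$, $E$ and $H$ be the fibers of $\mathcal A$, $\mathcal E$ and $\mathcal H$ at a point of $\mathcal M(K)$. For a differential field $F\supseteq K$ and $e\in E(F)$, the derivative $\partial e$ is a tangent vector to $\mathcal E$ at $e$. We define
$$\ell(e)=\theta(\partial e)\in H\otimes_KF.$$
Endomorphisms of $A$ act on $E$, on $H$ and on $\operatorname{Lie}A$, compatibly with $\pi$. Their action on $H$ is horizontal.

**Lemma 3.1.** *Let $x\in A(K)$ lie in a special subvariety $\xi'+B'$, and let $\alpha\in\operatorname{End}(A)$ vanish on $B'$. Then $x$ has a lift $e\in E(K)$ with $\alpha\,\ell(e)=0$.*

*Proof.* Write $x=\xi'+y$. Lift $\xi'$ to a torsion point of $E$, lift $y$ to the image of the universal vector extension of $B'$, and let $e$ be the sum. Regard these points as holomorphic functions of $t$ on a small disc. A logarithm of the torsion point is a rational combination of periods, so it is horizontal. The lift of $y$ has a logarithm in the homology of $B'$, which is killed by $\alpha$. Thus $\alpha\,\ell(e)=\nabla(\alpha\log e)=0$. ∎

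We now fix charts, once for each $g$. Locally on $\mathcal M$, embed $\mathcal A$ in projective space by four times the polarization. Cover $\mathcal E$ by finitely many affine open sets $\mathcal U$, each mapping into a standard affine chart of this projective space. We require each $\mathcal U$ to lie over an affine open subset of $\mathcal M$ on which $\mathcal H$ and $\operatorname{Lie}(\mathcal A/\mathcal M)$ are free. Choose a closed embedding $\mathcal U\subseteq\mathbb A^N$ whose coordinates $z_1,\dots,z_N$ include the coordinates on $\mathcal M$ and on the affine chart.

Then $\pi$ is a linear projection, and the following are given by polynomials of degree at most $C$:

- the equations of $E\cap\mathcal U$;
- the coefficients of $\theta=\sum\theta_i(z)\,dz_i$;
- the derivatives of the affine coordinates of $A$ along a basis of $\operatorname{Lie}A$.

Two line bundles representing four times the polarization differ by a translation, so they give the same degrees. In Section 5 we bound the degree of a proper closed subset containing the exceptional points. For that purpose we may use the embedding fixed here.

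## 4. Involutive Subvarieties

### 4.1. A degree estimate

Consider a system of differential equations on $\mathbb A^N_K$ of the form
$$\sum_{i=1}^Na_{ji}(z)\,\partial z_i=0\quad(j\in J),\qquad a_{ji}\in K[z].\tag{4.1}$$

**Definition 4.1.** A subvariety $S\subseteq\mathbb A^N_K$ is **involutive** if $\partial$ extends to a derivation of $K(S)$ for which the generic point of $S$ solves (4.1).

The next proposition adapts the prolongation argument of [HP00].

**Proposition 4.2.** *Let $X\subseteq\mathbb A^N_K$ be locally closed. Assume that $\overline X$ and all the $a_{ji}$ have degree at most $D$. Then the solutions of (4.1) in $X(K)$ lie in finitely many involutive subvarieties whose generic points belong to $X$. The sum of their degrees is at most $(2D)^{c(N)}$, where $c(N)$ depends only on $N$.*

*Proof.* Let $S$ be a subvariety of degree $e$ with generic point in $X$. For $f\in K[z]$, let $f^\partial$ be obtained by differentiating the coefficients. Consider the following linear equations in $v=(v_1,\dots,v_N)$:
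$$\sum_ia_{ji}(z)v_i=0,\qquad\sum_i\frac{\partial f}{\partial z_i}(z)v_i=-f^\partial(z).\tag{4.2}$$
Here $f$ runs over the polynomials of degree at most $e$ vanishing on $S$. These generate the ideal of $S$ at its generic point, so $S$ is involutive exactly when (4.2) is solvable over $K(S)$.

Suppose that $S$ is not involutive, and let $\rho$ be the generic rank on $S$ of the coefficient matrix of (4.2). Then the augmented matrix has a minor $P$ of size $\rho+1$ that does not vanish identically on $S$. We have $\deg P\le(N+1)\max(e,D)$.

If $z\in S(K)$ solves (4.1), then $v=\partial z$ solves (4.2). The two matrices therefore have the same rank at $z$, and this rank is at most $\rho$. Hence $P(z)=0$. We may thus replace $S$ by the components of $S\cap\{P=0\}$ that meet $X$. Their generic points lie in $X$, because $X$ is locally closed. Their degrees sum to at most $(N+1)e\max(e,D)$.

Start from the components of $\overline X$, and apply this replacement to every non-involutive member. Each replacement lowers the dimension, so the process ends after at most $N+1$ rounds. A bound $e'\ge D$ for the total degree becomes at most $(N+1)e'^2$ in each round. ∎

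### 4.2. Monodromy and Ax–Schanuel

We use two known results. The first is due to André [And92, Theorem 3 and its proof]; see also [And25]. The semisimplicity assertion is due to Deligne.

**Theorem 4.3.** *Let $x$ be a section of an abelian scheme over a smooth connected complex variety. Assume that the geometric generic fiber has zero trace over $\mathbb C$, and let $\xi+B$ be the special closure of $x$ in that fiber. Consider the affine action of monodromy on the logarithms of $x$. The identity component of its Zariski closure is an extension of a semisimple group $G$ by the full group of translations $H_1(B,\mathbb C)$. Here $G$ is the connected algebraic monodromy group of the abelian scheme.*

A connected algebraic group is **sparse** if no proper Lie subalgebra has the whole Lie algebra as its algebraic hull. The group in Theorem 4.3 is sparse. Indeed, $G$ has no invariants in $H_1(B,\mathbb C)$ by the theorem of the fixed part, so the Lie algebra of the extension is perfect. By Chevalley's theorem, a Lie subalgebra and its algebraic hull have the same derived algebra.

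The second result is the Ax–Schanuel theorem of Blázquez-Sanz–Casale–Freitag–Nagloo [BCFN21, Theorem A]. We state it for connections with regular singularities, whose differential Galois groups are their algebraic monodromy groups.

**Theorem 4.4.** *Let $\mathbb G$ be a connected sparse linear algebraic group. Let $P\to\mathcal Z$ be a principal $\mathbb G$-bundle over a smooth complex variety, with a flat algebraic connection having regular singularities and Zariski dense monodromy. Let $Q\subseteq P$ be a subvariety, and let $R$ be an irreducible analytic component of its intersection with a horizontal leaf. If*
$$\dim Q<\dim R+\dim\mathbb G,$$
*then the image of $R$ lies in a subvariety of $\mathcal Z$ over whose smooth locus the algebraic monodromy group is a proper subgroup of $\mathbb G$.*

We return to the notation of Section 3, and assume that $A$ has zero $K/\mathbb C$-trace.

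**Proposition 4.5.** *Let $\varphi\in\operatorname{End}(A)\otimes\mathbb C$, and let $Z\subseteq E$ be a subvariety with generic point $e$. Assume that $\partial$ extends to a derivation of $K(Z)$ with $\varphi\,\ell(e)=0$. Put $Y_0=\overline{\pi(Z)}$ and write $\langle Y_0\rangle=\xi+B$. Then*
$$\varphi(T_{\pi(e)}Y_0)\supseteq\varphi(\operatorname{Lie}B).$$

*Proof.* Choose a smooth complex curve $T$ over which $A$, its endomorphisms, $\xi$, $B$ and $Z$ spread out. Let $\mathcal Z\to T$ be a smooth model of an open subset of $Z$. After shrinking, the given derivation is a vector field $\partial$ on $\mathcal Z$ with
$$\partial t=1,\qquad\varphi\,\theta(\partial)=0.\tag{4.3}$$
Regard $e$ and $x=\pi(e)$ as sections over $\mathcal Z$. After passing to a finite étale cover, the algebraic monodromy group $\mathbb G$ of $\log e$ is connected. By Theorem 4.3, it is an extension of $G$ by $\Lambda_B=H_1(B,\mathbb C)$.

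Let $\Lambda$ be the complex homology of a reference fiber, and consider the bundle of affine isomorphisms $\Lambda\to\mathcal H_z$ over $\mathcal Z$. It has a flat algebraic connection whose horizontal sections are $v\mapsto h(v)-u$, where $h$ is a horizontal linear frame and $\nabla u=\theta$. This is the Gauss–Manin connection of the $1$-motive defined by $x$, so it has regular singularities.

Let $\mathcal L$ be the leaf obtained by analytic continuation of $v\mapsto v-\log e$. Its Zariski closure $P$ is a principal $\mathbb G$-bundle. Define an algebraic map
$$f:P\to\Lambda,\qquad f(h)=\varphi\bigl(h^{-1}(0)\bigr).$$
Along $\mathcal L$, this map is $\varphi\log e$ written in horizontal coordinates, so its differential along $\mathcal L$ is $\varphi\theta$. The action of $\Lambda_B$ on $P$ shows that the image of $df$ contains $\varphi\Lambda_B$ everywhere.

There are countably many special subvarieties properly contained in $\xi+B$. For each of them, the locus where $x$ lies in its closure in the abelian scheme is a proper closed subset of $\mathcal Z$. Choose $p\in\mathcal L$ lying over none of these subsets, such that both $f$ and $f|_{\mathcal L}$ have maximal rank at $p$. This is possible because $\mathcal L$ is Zariski dense in $P$. Call these ranks $\rho$ and $\rho'$.

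We claim that $\rho'=\rho$. Suppose instead that $\rho'<\rho$. Let $Q$ be the component through $p$ of the fiber of $f$, and let $R$ be the component through $p$ of $Q\cap\mathcal L$. Then
$$\dim Q=\dim\mathcal Z+\dim\mathbb G-\rho<\dim\mathcal Z+\dim\mathbb G-\rho'=\dim R+\dim\mathbb G.$$
By Theorem 4.4, the image of $R$ lies in a subvariety $\mathcal Z'$ with smaller algebraic monodromy group.

By (4.3), the image of $R$ contains an integral curve of $\partial$. Hence $\mathcal Z'$ dominates $T$. The abelian scheme over $\mathcal Z'$ therefore still has zero trace and connected algebraic monodromy group $G$, so it is the group of translations that has become smaller. By Theorem 4.3, the section $x|_{\mathcal Z'}$ lies in a special subvariety properly contained in $\xi+B$. This contradicts the choice of $p$, and proves the claim.

It follows that $df$ and $d(f|_{\mathcal L})$ have the same image at $p$. Thus $\varphi\theta(T_z\mathcal Z)\supseteq\varphi\Lambda_B$ for very general $z$. By (4.3), we may replace $T_z\mathcal Z$ by the tangent space to the fiber of $\mathcal Z\to T$. Projecting from $\mathcal H$ to the Lie algebra of the abelian scheme gives the required inclusion at very general points. It is a rank condition, so it holds at the generic point. ∎

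## 5. Transversality to Special Subvarieties

We now prove Proposition 2.1, and with it Theorem 1.4.

*Proof of Proposition 2.1.* Write $n=\dim Y$ and $\langle Y\rangle=\xi+B$, and put $a=g-\dim B$. Choose a $\mathbb Z$-basis $\alpha_1,\dots,\alpha_m$ of $\operatorname{End}(A)$, so that $m\le4g^2$. For $w\in\mathbb A^m$, put $\varphi_w=\sum w_j\alpha_j$. For a smooth point $x$ of $Y$, put
$$\kappa(x,w)=\dim\varphi_w(\operatorname{Lie}A)-\dim\varphi_w(T_xY).$$
Define
$$X=\{(e,w)\in E\times\mathbb A^m:\ \pi(e)\in Y^{\mathrm{sm}},\ \kappa(\pi(e),w)\ge a+1\},$$
and consider on $X$ the system
$$\varphi_w\,\ell(e)=0,\qquad\partial w=0.\tag{5.1}$$

**Step 1: Smooth exceptional points lift to solutions.** Suppose that (1.1) fails for a special subvariety $\xi'+B'$ through $x\in Y^{\mathrm{sm}}(K)$. After replacing it with the component through $x$ of its intersection with $\langle Y\rangle$, we may assume that $B'\subseteq B$. Then $T_xY+\operatorname{Lie}B'$ is a proper subspace of $\operatorname{Lie}B$.

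By Poincaré reducibility, there is $w\in\mathbb Z^m$ such that $B'$ is the identity component of $\ker\varphi_w$. We have
$$\kappa(x,w)=g-\dim(T_xY+\operatorname{Lie}B')\ge a+1.$$
By Lemma 3.1, $x$ lifts to a solution $(e,w)\in X(K)$ of (5.1).

**Step 2: The degree bound.** Work in one of the charts $\mathcal U$ of Section 3. Differentiate the equations of degree at most $d$ of $Y$ along a basis of $\operatorname{Lie}A$. This gives a matrix $J$ with $g$ columns and entries of degree at most $Cd$. The smooth locus of $Y$ is defined by $\operatorname{rank}J=g-n$, and there $\ker J=T_xY$.

Let $\rho$ be the rank of $\varphi_w$ on $\operatorname{Lie}A$, and let $\tau$ be the rank of the matrix obtained by stacking $J$ and $\varphi_w$. Then
$$\kappa=\rho+(g-n)-\tau.$$
In this chart, $X$ is therefore the union of at most $(g+1)^2$ locally closed sets, obtained by fixing $\rho$ and $\tau$. Each is open in a closed set defined by polynomials of degree at most $Cd$ in at most $C$ variables. Its closure has degree at most $(2d)^C$.

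The system (5.1) has the form (4.1), with coefficients of degree at most $C$. Here the matrices of the $\alpha_j$ enter only as coefficients in $K$, so their size plays no role. By Proposition 4.2, the solutions in $X(K)$ lie in involutive subvarieties $S_1,\dots,S_k$ with generic points in $X$ and total degree at most $(2d)^C$.

**Step 3: No $S_i$ dominates $Y$.** Suppose that $S=S_i$ does. Let $(e,w)$ be its generic point, so that $x=\pi(e)$ is generic in $Y$ over $K$. Extend the derivation of $K(S)$ to an algebraic closure $F$. Let $\mathcal C$ be the field of constants of $F$, and let $K'$ be the algebraic closure of $\mathcal C(t)$ in $F$. Then $K\subseteq K'$ and $w\in\mathcal C^m$.

The field $\mathcal C$ is algebraically closed and has the cardinality of $\mathbb C$. Hence $(K',\partial)$ is isomorphic over $\overline{\mathbb Q}$ to $(\overline{\mathbb C(t)},d/dt)$. The $K'/\mathcal C$-trace of $A$ is zero, because each simple factor has a moduli coordinate with nonzero derivative, as in Lemma 2.2.

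Let $Z\subseteq E_{K'}$ be the Zariski closure of $e$. Its function field $K'(e)$ is the compositum of $K'$ and $K(S)$, so it is stable under $\partial$. Proposition 4.5 thus applies over $K'$ to $Z$ and $\varphi_w$.

Put $Y_0=\overline{\pi(Z)}\subseteq Y_{K'}$. The special subvariety $\langle Y_0\rangle$ is defined over $K$ and contains $x$, so it contains $Y$. Therefore $\langle Y_0\rangle=\xi+B$, and we obtain
$$\varphi_w(T_xY)\supseteq\varphi_w(T_xY_0)\supseteq\varphi_w(\operatorname{Lie}B).$$
This gives
$$\kappa(x,w)\le\dim\varphi_w(\operatorname{Lie}A)-\dim\varphi_w(\operatorname{Lie}B)\le a,$$
contradicting $(e,w)\in X$.

Finally, the singular locus of $Y$ is cut out by minors of $J$, so it has degree at most $(2d)^C$. Its union with the closures of the images of the $S_i$ is a proper closed subset of $Y$ of degree at most $(2d)^C$. By Step 1 this subset contains every exceptional point. A hypersurface of at most this degree contains it and misses a point of $Y$. ∎

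## 6. Uniform Bounds for Optimal Subvarieties

Transversality controls the subvarieties of smaller defect.

**Lemma 6.1.** *In the setting of Theorem 1.4, every subvariety $W\subseteq Y$ with $\delta(W)<\delta(Y)$ is contained in $Y^\flat$.*

*Proof.* Suppose not, and choose a smooth point $x$ of $W$ outside $Y^\flat$. Write $\langle W\rangle=\xi'+B'$. Both $T_xY$ and $\operatorname{Lie}B'$ contain $T_xW$. By (1.1),
$$\dim B\le\dim Y+\dim B'-\dim W.$$
This says that $\delta(Y)\le\delta(W)$, a contradiction. ∎

*Proof of Theorem 1.2.* Put $\mathcal F_0=\{V\}$. For $0\le i<\dim V$, let $\mathcal F_{i+1}$ be the set of irreducible components of the divisors $Y^\flat$, for $Y\in\mathcal F_i$. The members of $\mathcal F_i$ have dimension $\dim V-i$. If $d_i$ is the sum of their degrees, then Theorem 1.4 gives $d_{i+1}\le(2d_i)^C$. There are at most $g$ steps, so
$$\sum_id_i\le(2d)^{c(g)}.$$

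Let $W$ be optimal for $V$. If $W\subsetneq Y$ for some $Y\in\mathcal F_i$, then $\delta(W)<\delta(Y)$. By Lemma 6.1, $W$ lies in a member of $\mathcal F_{i+1}$. By induction, $W$ is itself a member of $\mathcal F_{\dim V-\dim W}$, and the bound follows. ∎

*Proof of Theorem 1.3.* Choose $\gamma=(\gamma_1,\dots,\gamma_r)\in\Gamma^r$ spanning $\Gamma\otimes\mathbb Q$, and put $Y=V\times\{\gamma\}\subseteq A^{1+r}$. The abelian variety $A^{1+r}$ is traceless, and $Y$ has degree at most $d$ for the product polarization. Since $V-V$ generates $A$, we have $\langle Y\rangle=A\times\langle\gamma\rangle$. Hence
$$\delta(Y)=g-\dim V+\dim\langle\gamma\rangle.$$

Let $x\in V\cap(\Gamma+H)$, where $H$ is an algebraic subgroup with $\dim H<g-\dim V$. Then $Nx-\sum n_i\gamma_i\in H$ for some integers $N\ge1$ and $n_i$. So $(x,\gamma)$ lies in
$$\Bigl\{(y,z)\in A\times\langle\gamma\rangle:\ Ny-\sum n_iz_i\in H\Bigr\}.$$
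This is a finite union of special subvarieties of dimension $\dim H+\dim\langle\gamma\rangle<\delta(Y)$. By Lemma 6.1, we have $(x,\gamma)\in Y^\flat$. Theorem 1.4 in dimension $g(r+1)$ gives the degree bound. ∎
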